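\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{claim}[lemma]{Claim}

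\title{Strongly Dense Hitchin Representations in Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split real simple Lie group of rank at least $2$ and let $\Gamma$ be a lattice in $G$, uniform or not. We prove that every $G$-Hitchin representation of a closed surface group can be moved into $\Gamma$ by an arbitrarily small perturbation on a finite cover. Outside six types of small rank, we also prove that strong density holds on open subsets of the Hitchin components of suitable covers, and that it survives such perturbations there. It follows that, outside these six types, every lattice contains a closed surface group all of whose non-abelian subgroups are Zariski dense. This applies to $\SL_n(\bZ)$ for every $n\ge 5$.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $G$ is the identity component of the split real form of a complex simple adjoint group of rank at least $2$, and $\Lambda$ is the fundamental group of a closed orientable surface $S$ of genus at least $2$. Following Breuillard, Green, Guralnick and Tao \cite{BGGT}, a representation $\Lambda\to G$ is called \emph{strongly dense} if the images of any two non-commuting elements generate a Zariski dense subgroup. Long, Reid and Wolff \cite{LRW} showed that generic $\PSL_n(\bR)$-Hitchin representations are strongly dense; see also \cite{BGL}. Jung \cite{Jung} obtained the same conclusion for many orbifolds when the Weyl group contains $-1$. He also studied when the Jordan projections of a generic Hitchin representation avoid a given hyperplane, starting from the question whether the middle eigenvalue can always differ from $1$.

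In these results ``generic'' means outside countably many proper subvarieties, and strong density is in fact not an open condition \cite[Theorem~5.9]{Jung26}. They therefore give no information on the countably many representations with values in a given lattice.

\begin{question}\label{qu:main}
Does every lattice in $G$ contain the image of a strongly dense Hitchin representation?
\end{question}

Whether Zariski dense groups contain strongly dense \emph{free} subgroups was asked in \cite{BGGT}. For surface groups, earlier work aims at the weaker property of Zariski density. Zariski dense Hitchin subgroups of $\SL_n(\bZ)$ were found by Long, Reid and Thistlethwaite \cite{LRT} for $n=3$, and by Long and Thistlethwaite \cite{LT4,LTodd} for $n=4$ and for odd $n$. Audibert \cite{Aud1,Aud2} treated many further lattices by bending arithmetic Fuchsian groups; see also \cite{genus2} for surfaces of genus two in uniform lattices of $\PSL_n(\bR)$. Kahn, Labourie and Mozes \cite{KLM} construct surface subgroups in all uniform lattices of many semisimple groups, under a flip assumption that fails for split groups.

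To state our answer we use the perturbations considered by Bowen \cite{Bowen}. Fix a left-invariant Riemannian distance $d$ on $G$ and a finite generating set $\Sigma$ of $\Lambda$. A representation $\rho'$ of a finite index subgroup $\Lambda'<\Lambda$ is \emph{$\epsilon$-close} to $\rho:\Lambda\to G$ if there is a map $\phi:\Lambda\to G$ with
\begin{equation}\label{eq:close}
\phi(\gamma'\gamma)=\rho'(\gamma')\phi(\gamma),\qquad d\big(\phi(\gamma s),\phi(\gamma)\rho(s)\big)\le\epsilon
\qquad(\gamma'\in\Lambda',\ \gamma\in\Lambda,\ s\in\Sigma).
\end{equation}
We call $G$ \emph{small} if it has type $A_2$, $A_3$, $B_2=C_2$, $B_3$, $D_4$ or $D_5$.

\begin{theorem}\label{thm:main}
Assume that $G$ is not small and let $\Gamma$ be any lattice in $G$. For every Hitchin representation $\rho:\Lambda\to G$ and every $\epsilon>0$, some finite index subgroup of $\Lambda$ has a strongly dense Hitchin representation which is $\epsilon$-close to $\rho$ and takes values in $\Gamma$.
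\end{theorem}

In particular $\SL_n(\bZ)$ for $n\ge5$, $\operatorname{Sp}_{2n}(\bZ)$ for $n\ge3$, and all lattices in the five split exceptional groups contain strongly dense closed surface groups. We are not aware of an earlier example in any $\SL_n(\bZ)$.

Theorem~\ref{thm:main} combines two independent results. Say that a Hitchin representation is \emph{stably strongly dense} if, for some $\epsilon>0$, all representations $\epsilon$-close to it are strongly dense.

\begin{theorem}\label{thm:open}
Assume that $G$ is not small and let $\rho:\Lambda\to G$ be a Zariski dense Hitchin representation. There are a finite index subgroup $\Lambda'<\Lambda$ and a neighborhood of $\rho|\Lambda'$ in $\operatorname{Hom}(\Lambda',G)$ in which the stably strongly dense representations contain an open set of full measure.
\end{theorem}

\begin{theorem}\label{thm:approx}
Let $\Gamma$ be any lattice in $G$, where $G$ may be small. For every Hitchin representation $\rho:\Lambda\to G$ and every $\epsilon>0$, there is a Hitchin representation with values in $\Gamma$ which is $\epsilon$-close to $\rho$.
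\end{theorem}

For uniform lattices in $\PSL_2(\bR)$, the statement of Theorem~\ref{thm:approx} is the Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM}. For $\PSL_2(\bZ)$ it is false. Thus cusps cease to be an obstruction in higher rank.

By choosing the lattice, we can realize the generic behavior of eigenvalues as well. Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the Jordan projection of $\PSL_n(\bR)$.

\begin{corollary}\label{cor:eigen}
Let $n\ge5$. For every $\PSL_n(\bR)$-Hitchin representation and every $\epsilon>0$, there is an $\epsilon$-close strongly dense Hitchin representation $\rho'$ into a uniform lattice such that $\lambda_i(\rho'(\gamma))\ne0$ for all $i$ and all $\gamma\ne1$. If $n$ is prime, the vectors $\lambda(\rho'(\gamma))$, $\gamma\neq1$, avoid every linear hyperplane of $\{\sum\lambda_i=0\}$ defined over the real algebraic numbers.
\end{corollary}

For Theorem~\ref{thm:open}, we observe that a non-abelian subgroup which is not Zariski dense forces three points of the limit curve into a subvariety of codimension at least $4$, while triples of points on a curve form a $3$-dimensional set. As in \cite{Jung}, the deformations we need are Goldman flows. For Theorem~\ref{thm:approx}, we approximate the action of $\Lambda$ on $\Gamma\backslash G$ by permutations of a finite set. This gives a branched cover of $S$. We move all the branch points over one small ball of $\Gamma\backslash G$ and cancel them there, using the fact that an even permutation is a commutator.

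\subsection*{Organization}
Section~\ref{sec:background} collects the facts we use about Hitchin representations. Section~\ref{sec:triples} studies triples on the limit curve. Section~\ref{sec:models} builds the finite approximations and deals with the cusps, and Section~\ref{sec:moving} gives the tools for modifying them. The theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:discussion} lists what remains open. A stability lemma is proved in Appendix~\ref{app:stability}.

\section{Background}\label{sec:background}

\subsection{Lie theory and Hitchin representations}
Let $K_G$ be a maximal compact subgroup of $G$, let $A=\exp\fa$ be a compatible split torus, and let $N^\pm$ be opposite maximal unipotent subgroups normalized by $A$. Let $\cF$ be the full flag variety and $F^\pm\in\cF$ the flag fixed by $N^\pm$. We write $\kappa:G\to\overline{\fa^+}$ for the Cartan projection and $\alpha_{\max}$ for the highest root. The letter $\alpha$ always denotes a simple root, and $C$, $c$ denote positive constants which may change from line to line.

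Fix a hyperbolic structure on $S$ and a point $o\in\bH^2$, and put $|\gamma|=d(o,\gamma o)$. The number $D$ is always larger than the diameter of $S$. We use four known facts.

\begin{itemize}
\item[(H1)] \cite{FG} A representation $\rho$ is Hitchin if and only if it has a continuous equivariant positive map $\xi=\xi_\rho:\partial\bH^2\to\cF$. For $\gamma\neq1$, the element $\rho(\gamma)$ is then conjugate into $\exp\fa^+$, and $\xi$ sends the attracting point of $\gamma$ to its attracting flag. Positivity of a tuple is open and $G$-invariant, it passes to subtuples, and it can be checked on the quadrilaterals of one triangulation. A positive triple has trivial stabilizer.

\item[(H2)] \cite{Labourie}, \cite[Theorem~A]{GLW} Hitchin representations are Borel Anosov. Concretely, given $D$ there are a compact $\Omega\subset G$ and $c,C>0$ with the following property. Let $\ell$ be a geodesic from $x^-$ to $x^+$ and let $\gamma_io$ be within $D$ of $\ell(r_i)$, where $r_0\le r_1\le\cdots$. Then there are $u_i\in\Omega$ and $v_i\in\fa$ with
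\[
u_iF^\pm=\xi(\gamma_i^{-1}x^\pm),\quad \rho(\gamma_{i-1}^{-1}\gamma_i)=u_{i-1}e^{v_i}u_i^{-1},\quad \alpha(v_i)\ge c(r_i-r_{i-1})-C
\]
for all $\alpha$. The data $\Omega,c,C$ are locally uniform in $\rho$.

\item[(H3)] \cite[Theorem~6.1]{BCLS} The flag $\xi_\rho(x)$ is analytic in $\rho$. This flag and its derivative in $\rho$ are continuous in $(\rho,x)$.

\item[(H4)] \cite[Theorem~B]{Sambarino} If $\Delta<\Lambda$ is non-abelian, the identity component of the Zariski closure of $\rho(\Delta)$ contains a principal $\PSL_2$. The proper connected subgroups with this property form finitely many conjugacy classes. They are the principal $A_1$ and
\[
B_k\subset A_{2k},\quad C_k\subset A_{2k-1},\quad B_{n-1}\subset D_n,\quad F_4\subset E_6,\quad G_2\subset B_3,A_6,D_4.
\]
\end{itemize}

In (H2), $v_i$ is at bounded distance from $\kappa(\rho(\gamma_{i-1}^{-1}\gamma_i))$. Since $e^{v_i}$ contracts a neighborhood of $F^+$, there is $\epsilon_0>0$ such that
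\begin{equation}\label{eq:contract}
\rho(\gamma)\text{ is }Ce^{-c|\gamma|}\text{-Lipschitz on the $\epsilon_0$-ball about }\xi(\gamma^{-1}x)
\end{equation}
whenever $\gamma o$ is within $D$ of the ray $[o,x)$.

The next estimate is due to Potrie and Sambarino \cite{PS} for $\PSL_n(\bR)$. We include a proof valid for all $G$.

\begin{lemma}\label{lem:growth}
If $\rho$ is Hitchin and $p>1$, then $\sum_{\gamma\in\Lambda}e^{-p\alpha(\kappa(\rho(\gamma)))}<\infty$ for every $\alpha$.
\end{lemma}
\begin{proof}
Use an upper half-plane model. Finitely many such models reduce the claim to those $\gamma$ for which $\gamma o=x+h\sqrt{-1}$ with $|x|\le1$ and $h\le1$. Write $\xi(\infty)=gF^-$ and $\xi(x)=g\,n(x)F^+$ with $n(x)\in N^-$. Let $\chi:N^-\to\bR$ be the character given by the coordinate of $-\alpha$. By positivity, $\chi(n(x))$ is strictly monotone in $x$.

The triples $\gamma^{-1}(\infty,x,x+h)$ lie in a compact set of triples of distinct points. Apply (H2) to the geodesic from $\infty$ to $x$, with $\gamma_0=1$ and $\gamma_1=\gamma$. We obtain $\xi(x+h)=u_0e^{v_1}ne^{-v_1}F^+$ with $n\in N^-$ and $|\chi(n)|\ge c$. The element $g^{-1}u_0$ is bounded and fixes $F^-$. Hence
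\[
|\chi(n(x+h))-\chi(n(x))|\ge c\,e^{-\alpha(\kappa(\rho(\gamma)))}.
\]
For each $j$, the intervals $[x,x+h]$ with $e^{-j-1}<h\le e^{-j}$ have bounded overlap. So the sum of $e^{-\alpha(\kappa(\rho(\gamma)))}$ over the corresponding $\gamma$ is bounded independently of $j$. Each term is at most $Ce^{-cj}$, and the lemma follows.
\end{proof}

Let $a_1,b_1,\dots,a_g,b_g$ be standard generators of $\Lambda$, with $\prod[a_j,b_j]=1$ and $[a,b]=aba^{-1}b^{-1}$. We refer to $(a_j,b_j)$ as the $j$th \emph{handle}.

\begin{lemma}\label{lem:free}
Let $\rho$ be Hitchin and fix $i$. Every small change of the $\rho(a_j),\rho(b_j)$ with $j\ne i$ extends to a nearby Hitchin representation, which depends smoothly on the change.
\end{lemma}
\begin{proof}
The centralizer of $\{\rho(a_i),\rho(b_i)\}$ fixes a positive triple, so it is trivial. Therefore the commutator map is a submersion at this pair \cite{Goldman84}. Apply the implicit function theorem.
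\end{proof}

Pairs generating a Zariski dense subgroup are open and dense in $G^2$ \cite[Theorem~4.1]{BGGT}. By Lemma~\ref{lem:free}, Zariski dense Hitchin representations are dense among Hitchin representations.

\subsection{Perturbations on finite covers}
Restrictions of $\rho$ to finite index subgroups, and small deformations of $\rho$, are $\epsilon$-close to $\rho$. The following lemma lets us use these two operations repeatedly.

\begin{lemma}\label{lem:trans}
Let $\rho_1:\Lambda_1\to G$ be $\epsilon$-close to $\rho$, and fix generators of $\Lambda_1$. If $\epsilon'$ is small enough, every representation $\epsilon'$-close to $\rho_1$ is $2\epsilon$-close to $\rho$.
\end{lemma}
\begin{proof}
Let $\phi_1:\Lambda\to G$ and $\phi_2:\Lambda_1\to G$ be the two maps in \eqref{eq:close}. Write $\Lambda=\bigsqcup\Lambda_1\gamma_i$ and put $\phi(\gamma\gamma_i)=\phi_2(\gamma)\phi_1(\gamma_i)$ for $\gamma\in\Lambda_1$. If $\gamma_is=\gamma'\gamma_j$ with $\gamma'\in\Lambda_1$, then $\phi(\gamma\gamma_is)$ is within $O(\epsilon')$ of $\phi_2(\gamma)\rho_1(\gamma')\phi_1(\gamma_j)=\phi_2(\gamma)\phi_1(\gamma_is)$. The latter is within $\epsilon$ of $\phi(\gamma\gamma_i)\rho(s)$.
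\end{proof}

We also need structural stability with constants that do not depend on the cover. The proof is in Appendix~\ref{app:stability}.

\begin{lemma}\label{lem:stability}
Let $\rho$ be Hitchin and $\epsilon_1>0$. If $\epsilon$ is small enough and $\rho',\phi$ satisfy \eqref{eq:close}, then $\rho'$ is Hitchin and
\[
d\big(\phi(\gamma)^{-1}\xi_{\rho'}(\gamma x),\xi_\rho(x)\big)\le\epsilon_1\qquad(\gamma\in\Lambda,\ x\in\partial\bH^2).
\]
\end{lemma}

\section{Triples on the Limit Curve}\label{sec:triples}
Let $\mathbf G$ be the complexification of $G$ and let $\mathbf H$ be one of the proper subgroups in (H4). A Borel subgroup of $\mathbf H$ contains a regular unipotent element of $\mathbf G$, so it lies in a unique Borel subgroup of $\mathbf G$. This embeds the flag variety $\cF_{\mathbf H}$ of $\mathbf H$ in that of $\mathbf G$. Let $\cZ\subset\cF^3$ be the set of real points of the Zariski closure of $\bigcup_{\mathbf H}\mathbf G\cdot\cF_{\mathbf H}^3$. It is closed and $G$-invariant. By a \emph{triple} we mean three distinct points of $\partial\bH^2$.

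\begin{lemma}\label{lem:criterion}
\leavevmode
\begin{itemize}
\item[(i)] If $G$ is not small, then $\cZ$ has codimension at least $4$.
\item[(ii)] The Hitchin representations whose limit map sends no triple into $\cZ$ form an open set, and they are stably strongly dense.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The dimension of $\mathbf G\cdot\cF_{\mathbf H}^3$ is at most $\dim\mathbf G-\dim\mathbf H+3\dim\cF_{\mathbf H}$. Its codimension is therefore at least $\nu(\mathbf G)-\nu(\mathbf H)$, where $\nu$ is the number of positive roots which are not simple. We have
\[
\nu(A_n)=\tfrac{n(n-1)}2,\quad \nu(B_n)=\nu(C_n)=n(n-1),\quad \nu(D_n)=n(n-2),
\]
and $\nu=4,20,30,56,112$ for $G_2,F_4,E_6,E_7,E_8$. For the first four inclusions in (H4) the differences are $k^2$, $(k-1)^2$, $n-2$ and $10$. For $G_2\subset A_6$ the difference is $11$, and for the principal $A_1$ it is $\nu(\mathbf G)$. All of these are at least $4$ when $G$ is not small.

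(ii) Suppose that $\Delta<\Lambda$ is non-abelian and $\rho(\Delta)$ is not Zariski dense. Let $\mathbf H$ be the identity component of its Zariski closure. Each non-trivial element of $\rho(\Delta)$ has a power in $\mathbf H$, whose attracting Borel subgroup meets $\mathbf H$ in a Borel subgroup. So the attracting flags of $\rho(\Delta)$ lie in $\cF_{\mathbf H}$, and three of them give a triple sent into $\cZ$.

Now assume that $\xi_\rho$ sends no triple into $\cZ$. There is a compact set of triples meeting every $\Lambda$-orbit, and its image is at positive distance from $\cZ$. By Lemma~\ref{lem:stability}, the limit map of an $\epsilon$-close representation sends no triple into $\cZ$ either, once $\epsilon$ is small.
\end{proof}

Next we show that Goldman flows on covers move any triple in all directions.

\begin{lemma}\label{lem:submersion}
Let $\rho$ be a Zariski dense Hitchin representation. There is a finite index subgroup $\Lambda'<\Lambda$ such that, for every triple $\tau$, the map $\Psi_\tau:\rho'\mapsto\xi_{\rho'}(\tau)\in\cF^3$ is a submersion at $\rho|\Lambda'\in\operatorname{Hom}(\Lambda',G)$.
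\end{lemma}
\begin{proof}
The conclusion for a given $\tau$ passes to smaller subgroups, and it is open in $\tau$ by (H3). It is invariant under $\Lambda$ when $\Lambda'$ is normal. Since $\Lambda$ acts cocompactly on triples, it suffices to treat one triple $\tau=(x,y,z)$. We may take $o$ on the geodesic $(x,y)$.

Consider axes $\ell=(p,q)$ of primitive elements of $\Lambda$ which separate $z$ from $x$ and $y$. Let $\fa_\ell$ be the Lie algebra of the stabilizer of $(\xi(p),\xi(q))$. The image under $\xi$ of any arc is Zariski dense in $\cF$, because finitely many translates of the arc cover the circle. The pairs $(p,q)$ are dense in a product of two arcs, so the $\fa_\ell$ span $\mathfrak g$. Thus the vectors $Z\cdot\xi(z)$, $Z\in\fa_\ell$, span the tangent space at $\xi(z)$.

Fix such $\ell$ and $Z$, and a large number $L$. Cyclic subgroups of $\Lambda$ are separable \cite{Scott}. Hence the stabilizer of $\ell$ lies in a finite index subgroup $\Lambda'$ such that distinct $\Lambda'$-translates of $\ell$ are at least $L$ apart. In that cover $\ell$ projects to a simple closed geodesic. The Goldman flow \cite{Goldman86} along it in the direction $Z$ is tangent to the cocycle
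\[
u(\gamma)=\sum\pm\Ad_{\rho(\gamma')}Z,
\]
where the sum is over the translates $\gamma'\ell$ separating $o$ from $\gamma o$. Differentiating the equivariance of the limit map gives
\[
\dot\xi(w)=u(\gamma)\cdot\xi(w)+\rho(\gamma)_*\dot\xi(\gamma^{-1}w).
\]
Let $\gamma o$ tend to $w$ at bounded distance from $[o,w)$. By \eqref{eq:contract} the last term tends to $0$, and so do the contributions of the boundedly many translates passing near $\gamma o$. Therefore
\[
\dot\xi(w)=\sum_{\gamma'\ell\text{ crossing }[o,w)}\pm\rho(\gamma')_*\big(Z\cdot\xi(\gamma'^{-1}w)\big).
\]
We can choose $\gamma'o$ within a distance of the crossing point that depends only on $\ell$. By \eqref{eq:contract}, a crossing at time $r$ contributes at most $Ce^{-cr}$, with constants independent of $\Lambda'$. Consequently the derivative of $\Psi_\tau$ along the flow tends to $(0,0,\pm Z\cdot\xi(z))$ as $L\to\infty$.

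Conjugation moves the transverse pair $(\xi(x),\xi(y))$ in all directions. So finitely many pairs $(\ell,Z)$, with $L$ large, give a surjective differential on a common finite cover.
\end{proof}

Finally, nearby limit curves are almost one-dimensional in a uniform way.

\begin{lemma}\label{lem:cover}
Let $\rho$ be Hitchin and $0<\theta<1$. There is a neighborhood $\cW$ of $\rho$ such that, for all small $r$, the circle is covered by at most $Cr^{-1-\theta}$ sets $J$ with $\operatorname{diam}\xi_{\rho'}(J)\le Cr^{1-\theta}$ for every $\rho'\in\cW$.
\end{lemma}
\begin{proof}
Let $J(\gamma)$ be the set of $x$ such that $[o,x)$ passes within $D$ of $\gamma o$, and put $r(\gamma)=\max_\alpha e^{-\alpha(\kappa(\rho(\gamma)))}\le Ce^{-c|\gamma|}$. Let $x,x'\in J(\gamma)$ with $|\gamma|$ large. Along the geodesic $(x^-,x)$ through $o$, (H2) gives $\rho'(\gamma)=ue^{v}u'^{-1}$. The point $\gamma^{-1}x'$ stays away from $\gamma^{-1}x^-$. Hence $\xi_{\rho'}(x')=ue^vne^{-v}F^+$ with $n\in N^-$ bounded, and
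\[
d(\xi_{\rho'}(x),\xi_{\rho'}(x'))\le C\max_\alpha e^{-\alpha(v)}.
\]
The vector $v$ is a sum of $O(|\gamma|)$ increments over unit times. By (H3), the frames in (H2) can be chosen so that each increment is uniformly close to the corresponding one for $\rho$. For small $\cW$ the right-hand side is therefore at most $Cr(\gamma)^{1-\theta}$.

Along a ray, $r(\gamma)$ tends to $0$ and changes by a bounded factor in unit time. So the sets $J(\gamma)$ with $r/C\le r(\gamma)\le r$ cover the circle. By Lemma~\ref{lem:growth} there are at most $Cr^{-1-\theta}$ of them.
\end{proof}

\section{Finite Models}\label{sec:models}
Let $\Gamma$ be a torsion-free lattice and let $X=\Gamma\backslash G$, with invariant probability measure $\vol$. The group $G$ acts on $X$ from the right. Let $\Sigma$ be a standard generating set of $\Lambda$. In this section $\rho$ is a Zariski dense Hitchin representation such that all orbits of $\rho(\Delta)$ in $X$ are dense, where $\Delta=\langle a_1,b_1\rangle$.

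\subsection{Excursions into the cusps}
The following proposition is trivial for uniform lattices. It is the only step in the proof of Theorem~\ref{thm:approx} that uses the rank of $G$.

\begin{proposition}\label{prop:cusp}
There are a compact set $K\subset X$ and a neighborhood $\cW$ of $\rho$ such that, for each $\rho'\in\cW$ and almost every $x\in X$, all components of $\{\gamma\mid x\rho'(\gamma)\notin K\}$ in the Cayley graph of $\Lambda$ are finite.
\end{proposition}

We use Oh's bound \cite[Theorem~1.1]{Oh} for the strongly orthogonal system $\{\alpha_{\max}\}$. It says that, for every $\theta<1/2$, the matrix coefficients of $K_G$-invariant unit vectors of mean zero in $L^2(X)$ are at most $Ce^{-\theta\alpha_{\max}(v)}$ at $e^v$, for $v\in\overline{\fa^+}$.

\begin{lemma}\label{lem:stay}
For $\theta<1/2$ there are $C$ and a compact set $\Omega_1\subset G$ with the following property. Let $E\subset X$ be open, let $v_1,\dots,v_k\in\fa$ satisfy $\alpha(v_i)\ge1$ for all $\alpha$, and put $A_i=e^{v_1+\dots+v_i}$. Then
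\[
\vol\{x\mid xA_i\in E\text{ for }1\le i\le k\}\le C^k\prod_{i=2}^k\big(e^{-\theta\alpha_{\max}(v_i)}+\vol(E\Omega_1)\big).
\]
\end{lemma}
\begin{proof}
Take compact neighborhoods $O^-\subset N^-$ and $O^+\subset AN^+$ of the identity and put $O=O^-O^+$. The sets $e^{-v}O^+e^v$, $v\in\overline{\fa^+}$, lie in one compact set $O'$. Let $g_0,g_1,\dots$ be independent and Haar uniform in a compact bi-$K_G$-invariant set containing $O'^{-1}O$. Put
\[
h_i=g_0e^{v_1}g_1e^{v_2}\cdots g_{i-1}e^{v_i}.
\]
Suppose that $h_i=n_iA_iw_i$ with $n_i\in N^-$ and $w_i\in O'$, as is the case for $i=0$. With a fixed conditional probability $c$ we have $w_ig_i=n_i'w_i'\in O^-O^+$. Then $h_{i+1}$ has the same form, with $n_{i+1}=n_iA_in_i'A_i^{-1}$. So with probability $c^k$ this continues up to $i=k$. The elements $A_i^{-1}n_i^{-1}n_kA_i$ are then products of geometrically decreasing factors. Hence $h_i\in n_kA_i\Omega'$ for all $i$, where $\Omega'$ is a fixed compact set.

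Put $\Omega_1=\Omega'K_G$ and let $\chi$ be the indicator function of $E\Omega_1$. Since $\vol$ is invariant under $n_k$, the volume in the statement is at most $c^{-k}$ times the probability that $xh_i\in E\Omega_1$ for all $i$, with $x$ random. This probability equals
\[
\int_X M_1\chi M_2\chi\cdots M_k\chi\,d\vol,\qquad M_i\varphi(x)=\mathbb E\,\varphi(xg_0e^{v_i}).
\]
All these operators preserve $K_G$-invariant functions. On such functions, separating the constants and using Oh's bound, $\chi M_i\chi$ has norm at most $\vol(E\Omega_1)+Ce^{-\theta\alpha_{\max}(v_i)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
We first treat geodesic rays.

\begin{claim}\label{claim:ray}
There are a compact set $K_0$ with non-empty interior and a neighborhood $\cW$ such that, for $\rho'\in\cW$ and almost every $x$, every ray from $o$ passes at distance less than $D$ from a point $\gamma o$ with $x\rho'(\gamma)\in K_0$.
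\end{claim}
\begin{proof}
For some $\theta<1/2$ the series $\sum_\gamma e^{-\theta\alpha_{\max}(\kappa(\rho(\gamma)))}$ converges. Indeed, outside type $A_2$ the highest root has height at least $3$, and Lemma~\ref{lem:growth} applies with $\theta=2/5$. In type $A_2$, the function $\frac12\alpha_{\max}\circ\kappa\circ\rho$ is the Hilbert displacement up to a bounded error. Its critical exponent is less than $1$ because $\rho$ is not Fuchsian \cite{Crampon}.

Given a ray from $o$ and a large $L$, choose $\gamma_io$ at distance less than $D$ from its point at time $iL$, with $\gamma_0=1$. The increments $\gamma_{i-1}^{-1}\gamma_i$ belong to the finite set $\Lambda_L=\{\gamma\mid L-2D\le|\gamma|\le L+2D\}$. Apply (H2) and Lemma~\ref{lem:stay} with $E=(X\setminus K_0)\Omega$, and sum over all sequences which arise in this way. The set of $x$ for which one of them satisfies $x\rho'(\gamma_i)\notin K_0$ for $1\le i\le k$ has volume at most
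\[
C|\Lambda_L|\Big(C\sum_{\gamma\in\Lambda_L}e^{-\theta\alpha_{\max}(\kappa(\rho'(\gamma)))}+C|\Lambda_L|\vol(E\Omega_1)\Big)^{k-1}.
\]
Here $C$ does not depend on $L$ or $K_0$. Choose first $L$, and then $\cW$ and $K_0$, so that the bracket is less than $1/2$. Now let $k\to\infty$.
\end{proof}

Next we construct paths which stay in a compact set. Choose finitely many half-planes $H$, each of visual angle less than $\pi/16$ from $o$, whose ideal arcs cover the circle. The surface $\Delta\backslash\bH^2$ has a funnel. So there are half-planes $H',H''$ such that every $\Delta$-translate of $H'$ is disjoint from $H''$. For each $H$ choose $\gamma',\gamma''\in\Lambda$ with
\[
\gamma'(H\cup\{o\})\subset H',\qquad \gamma''(\bH^2\setminus H'')\subset H.
\]
Every element of $\gamma''\Delta\gamma'$ maps $H\cup\{o\}$ into $H$. Since $\rho(\Delta)$ has dense orbits, each point of $K_0$ is sent into the interior of $K_0$ by one of these elements. Finitely many elements suffice, and after shrinking $\cW$ they work for all $\rho'\in\cW$.

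Thus, for $x\in K_0$, there are $s_1,s_2,\dots$ in a fixed finite set with $x\rho'(s_1\cdots s_i)\in K_0$ and $s_1\cdots s_io\in H$ for all $i\geq1$. These points are distinct because $o\notin H$. Joining them gives a proper broken geodesic from $o$, with bounded steps, inside the cone over $H$. We call it a \emph{barrier}.

Let $R$ be large and let $K$ be a compact set containing $K_0\rho'(\gamma)$ for all $|\gamma|\le R$ and $\rho'\in\cW$. Suppose that $\gamma_1,\gamma_2$ lie in one component of $\{\gamma\mid x\rho'(\gamma)\notin K\}$. We assert that $x\rho'(\gamma)\notin K_0$ whenever $\gamma o$ is within $D$ of $[\gamma_1o,\gamma_2o]$. Otherwise we may translate so that $\gamma=1$ and $x\in K_0$. Then $|\gamma_1|,|\gamma_2|>R$, so the rays from $o$ through $\gamma_1o$ and $\gamma_2o$ bound two sectors of angle at least $\pi/2$. Each sector contains a barrier. The union of these two barriers is a proper curve crossed exactly once by $[\gamma_1o,o]\cup[o,\gamma_2o]$, so it meets every path from $\gamma_1o$ to $\gamma_2o$. Any path from $\gamma_1$ to $\gamma_2$ in the Cayley graph therefore has a vertex within $R$ of a vertex of a barrier. This vertex sends $x$ into $K$, a contradiction.

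Consequently, if the component of $1$ is infinite, a limit of segments $[o,\gamma o]$ is a ray violating the conclusion of Claim~\ref{claim:ray}. So this component is finite for almost every $x$. By invariance of $\vol$, the same holds for all components.
\end{proof}

\subsection{Approximation by permutations}
Let $T\subset G$ be the closed ball of radius $\delta$ about $1$, and let $(\rho_t)_{t\in T}$ be a smooth family in $\cW$. Then $\Lambda$ acts on $X\times T$ by $(x,t)\gamma=(x\rho_t(\gamma),t)$. This action preserves the product $\mu$ of the Haar measures.

A \emph{model} is a free left $\Gamma$-set $Y$ with finitely many orbits, together with an equivariant map $f:Y\to G$ and an invariant map $t:Y\to T$. Each $\Gamma$-orbit thus lies over a point of $X\times T$. \emph{Permutations of $Y$ always commute with $\Gamma$ and act from the right.}

\begin{proposition}\label{prop:model}
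There is a compact set $K_1\subset X$ with the following property. For every $\eta>0$ and every finite Borel partition $\cP$ of $X\times T$, there are a model $Y$ and permutations $\hat s$, $s\in\Sigma$, such that:
\begin{itemize}
\item[(i)] $d(f(y\hat s),f(y)\rho_{t(y)}(s))\le\eta$ and $d(t(y\hat s),t(y))\le\eta$ for all $y$ and $s$;
\item[(ii)] $\Pi=\prod[\hat a_j,\hat b_j]$ fixes all points not lying over $K_1$, and $f$ maps each cycle of $\Pi$ to a set of diameter at most $\eta$;
\item[(iii)] for some $N$, which can be taken arbitrarily large, the number of $\Gamma$-orbits over each $P\in\cP$ is between $N\mu(P)$ and $2N\mu(P)$.
\end{itemize}
\end{proposition}
\begin{proof}
We adapt Bowen's counting argument for free groups \cite{Bowen}. Let $K_1$ contain $K\rho_t(\gamma)$ for all $t$ and all $\gamma$ of word length at most $4g$. We may assume that $\eta$ is much smaller than the injectivity radius on $K_1$. Refine $\cP$ so that $K_1\times T$ is a union of cells of diameter at most $\eta$. The \emph{color} of $z\in X\times T$ is the list of cells containing the points $z\gamma$, for $\gamma$ of word length at most $4g$.

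Call an edge $z\to zs$ \emph{rigid} if both ends lie outside $K\times T$, and \emph{loose} otherwise. A \emph{tile} is a component of the graph of rigid edges, possibly a single point. By Proposition~\ref{prop:cusp} almost every point lies in a finite tile. Label a loose edge by $s$ and the colors of its two ends. To a finite tile we attach an integer vector. It records the number of points of the tile in each cell and, for each label, the number of loose edges starting in the tile minus the number ending in it.

Integrate this vector, divided by the size of the tile, with respect to $\mu$. By invariance of $\mu$, the result has entry $\mu(P)$ for each cell and $0$ for each label. An integral in a finite-dimensional space is a non-negative combination of finitely many values of the integrand. The equations for the labels have integer coefficients, so we can approximate the weights by rational weights which still solve them. After clearing denominators we get a finite disjoint union $Y_0$ of tiles which satisfies the count in (iii), and in which outgoing and incoming loose edges can be matched by label. The rigid edges and the matching define permutations $\hat s$ of $Y_0$.

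Let $\pi:Y_0\to X\times T$ be the natural map. The points $\pi(y\hat s^{\pm1})$ and $\pi(y)s^{\pm1}$ have the same color. They are equal along rigid edges, and they lie in one small cell along loose edges. Let $Y\to Y_0$ be the pullback of $G\to X$. Each $\hat s$ has a lift satisfying (i).

By induction on the length, $\pi(y\hat w)$ and $\pi(y)w$ lie in the same cell for all words $w$ of length at most $4g$. So $\Pi$ preserves the cells. It moves $f$ by $O(\eta)$, so it also preserves each lift of a small cell. Finally, if $y$ does not lie over $K_1$, the relator is read from $y$ along rigid edges only, and $y\Pi=y$.
\end{proof}

\section{Moving Branch Points}\label{sec:moving}
The permutations $\hat s$ describe a cover of $S$ which is branched according to the cycles of $\Pi$. This section gives the two tools which remove the branching.

We let $\eta\to0$ while all other choices stay fixed, and the words ``bounded'' and ``$o(1)$'' refer to this limit. A \emph{gauge} is an equivariant map $F:Y\to G$. We will use the two gauges
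\[
f_0(y)=f(y),\qquad f_1(y)=f(y)t(y).
\]
Fix a gauge $F$. A permutation $\sigma$ \emph{tracks} $h\in G$ if $\sup_yd(F(y\sigma),F(y)h)=o(1)$. This is compatible with products and inverses, because right translations are Lipschitz.

A permutation $z$ is \emph{tight} if $F$ maps its cycles to sets of diameter $o(1)$ and its support lies over a fixed compact subset of $X$. In this case $z$ tracks $1$, and $z^\sigma=\sigma^{-1}z\sigma$ is tight whenever $\sigma$ tracks some element. Let $\cN(F)$ consist of the products of boundedly many tight permutations. For an open set $U\subset G$, let $\cN(F,U)$ consist of those products in which $F$ maps every non-trivial cycle of every factor into a $\Gamma$-translate of $U$.

The first tool is a form of the classical Hurwitz moves.

\begin{lemma}\label{lem:steer}
Let $a,b$ be permutations tracking $g_a,g_b\in G$, and assume that all orbits of $\langle g_a,g_b\rangle$ in $X$ are dense. Let $\zeta\in\cN(F)$ and let $U$ be a non-empty open set. Then
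\[
\zeta\,[a,b]=\zeta'\,[a',b']
\]
for some $\zeta'\in\cN(F,U)$ and some permutations $a',b'$ tracking $g_a,g_b$.
\end{lemma}
\begin{proof}
In any group we have
\[
z[a,b]=[za,b]\,z^{b^{-1}}=[a,z^ab]\,z^a,\qquad [a,b]\,z=z^{[a,b]^{-1}}[a,b].
\]
For tight $z$, these identities give two ways to rewrite $z[a,b]$ as $z^\sigma[a',b']$ with $a',b'$ tracking $g_a,g_b$. The permutation $\sigma$ tracks, respectively,
\[
u=g_b^{-1}[g_a,g_b]^{-1}=g_ag_b^{-1}g_a^{-1}\qquad\text{and}\qquad g_a[g_a,g_b]^{-1}=u^{-1}g_au.
\]
Both operations on triples $(z,a,b)$ are invertible, and these two elements generate $\langle g_a,g_b\rangle$. By iterating, we can make $\sigma$ track any given element of this group.

Let $U'$ be a ball whose closure lies in $U$. By density of orbits, a compact subset of $X$ is covered by finitely many open sets, each of which is sent into the image of $U'$ by an element of $\langle g_a,g_b\rangle$. By sorting cycles, write $\zeta=z_1\cdots z_k$ with $k$ bounded and each $z_i$ tight, so that all non-trivial cycles of $z_i$ meet the same one of these open sets. Use the operations above to replace $z_k$ by a conjugate whose non-trivial cycles are within $o(1)$ of $\Gamma U'$. Move this factor to the front. This conjugates it by a permutation tracking $1$. Repeat with $z_{k-1},\dots,z_1$.
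\end{proof}

The words used in this proof get longer as $U$ shrinks, and they amplify displacements. This is why the lemma needs displacements of size $o(1)$. The second tool reduces a displacement of size $\delta$ to that case, at the cost of alternating between $f_0$ and $f_1$. It rests on the following elementary lemma, whose first part is familiar from switching networks.

\begin{lemma}\label{lem:rows}
Let $M$ be a positive integer.
\begin{itemize}
\item[(i)] Let a finite set be partitioned into rows, and let $k$ disjoint subsets be called columns. Suppose that each row meets each column in at least $n\ge16$ points and has at most $Mkn$ points. Then every permutation is a product of at most $96M$ permutations, each of which has all its non-trivial cycles inside rows or all of them inside columns.
\item[(ii)] If $|W_1\cap W_2|\ge\max(2,|W_1\cup W_2|/M)$, then every element of $\Sym(W_1\cup W_2)$ is a product of $O(M)$ elements of $\Sym(W_1)\cup\Sym(W_2)$.
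\end{itemize}
\end{lemma}
\begin{proof}
Every permutation is a product of two involutions, so we consider an involution.

(i) Distribute its transpositions greedily among $16M$ classes, so that each class moves at most $kn/4$ points of each row. This is possible: a class with no room for two more points of a row already uses more than $kn/8$ of them, and fewer than $8M$ classes can do so.

Within one class, assign successively to each transposition $(y\,y')$ two unused points of a common column, one in the row of $y$ and one in the row of $y'$. In each row, at most $kn/(4(n-1))<k/2$ columns have fewer than two unused points, so a suitable column exists. The assignment extends to a permutation preserving the rows. It conjugates the product of the class to an involution whose transpositions lie in columns.

(ii) The involution is a product of $O(M)$ involutions which move at most $|W_1\cap W_2|$ points. Each of these is conjugated into $\Sym(W_1)$ by an element of $\Sym(W_2)$.
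\end{proof}

Let $B(r)\subset G$ be the open ball of radius $r$ about $1$, and put $W(r)=f^{-1}(B(r))$. When $B(r)$ embeds in $X$, we extend the elements of $\Sym(W(r))$ equivariantly to $\Gamma W(r)$ and by the identity elsewhere.

\begin{lemma}\label{lem:factor}
For every $C_1\ge2$ there is $m_0$ with the following property. If $\delta$ is small, $\eta<\delta/100$, and $\cP$ and $N$ in Proposition~\ref{prop:model} are suitably chosen, then each element of $\Sym(W(C_1\delta))$ is a product of $m_0$ elements of $\Sym(W(2C_1\delta))$, each tight for $f_0$ or for $f_1$. The number $m_0$ depends only on $(G,d)$ and $C_1$.
\end{lemma}
\begin{proof}
Cover $B(4C_1\delta)$ by disjoint Borel sets $Q$ of diameter at most $\eta$ whose volumes agree up to a factor depending only on $(G,d)$. Voronoi cells of a net will do. Let $\cP$ contain the sets $\{(x,t)\mid x\in Q,\ xt\in Q'\}$. The measure of such a set is at most the product of the Haar measures of $Q$ and $Q'$. Equality holds if all distances between $Q$ and $Q'$ are at most $\delta$, and the set is empty if $d(Q,Q')>\delta$.

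Let $B'$ be a ball of radius $\delta/3$ centered in $B(C_1\delta)$. Take as rows the sets $f_0^{-1}(Q)$ with $Q$ meeting $B'$. Inside their union, take as columns the sets $f_1^{-1}(Q')$ with $Q'$ meeting $B'$. By Proposition~\ref{prop:model}(iii), the hypothesis of Lemma~\ref{lem:rows}(i) holds with $M$ depending only on $(G,d)$. This gives the required factorization for elements of $\Sym(f^{-1}(B'))$.

Now cover $B(C_1\delta)$ by balls of radius $\delta/4$ centered in it, each meeting an earlier one, their number depending only on $(G,d)$ and $C_1$. When two of them meet, the concentric balls of radius $\delta/3$ share a ball of radius $\delta/12$. Apply Lemma~\ref{lem:rows}(ii) once for each ball.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proof}
We start with a version of the closing lemma.

\begin{lemma}\label{lem:roots}
Every element conjugate into $\exp\fa^+$ is a limit of elements having a positive power in $\Gamma$.
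\end{lemma}
\begin{proof}
After conjugating $\Gamma$, let the element be $h\in\exp\fa^+$. By the Howe--Moore theorem, $\Gamma$ meets $Oh^kO$ for any neighborhood $O$ of $1$ and all large $k$. So some $\gamma\in\Gamma$ is conjugate, by an element near $1$, to $h^kw$ with $w$ near $1$. By contraction, $h^kw$ fixes flags near $F^+$ and $F^-$. Write them as $uF^\pm$ with $u\in N^-N^+$ near $1$. Then $u^{-1}h^kwu=h^kz$, where $z$ centralizes $A$. Since $wu=(h^{-k}uh^k)z\in N^-N^+z$ and $wu$ is near $1$, the element $z$ is near $1$ and lies in $A$. A conjugate of $hz^{1/k}$ is a $k$th root of $\gamma$ close to $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: approx}]
We may assume that $\Gamma$ is torsion-free. By Lemmas~\ref{lem:trans} and~\ref{lem:stability}, we may pass to finite covers and make arbitrarily small deformations of $\rho$, and the representation we produce is automatically Hitchin.

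\smallskip\noindent\emph{Step 1: choice of the surface.}
By Lemmas~\ref{lem:free} and~\ref{lem:roots}, we may assume that $\rho(a_1)^k$ and $\rho(b_1)^k$ lie in $\Gamma$. In the $(\bZ/k)^2$-cover associated with the first handle, $a_1^k$ and $b_1^k$ lift to simple loops crossing once. This cover therefore has a handle $(a,b)$ with
\[
\gamma_a:=\rho(a)\in\Gamma,\qquad\gamma_b:=\rho(b)\in\Gamma.
\]
Let $L\ge2$ be a Lipschitz constant for the right translations by $\gamma_a^{\pm1}$ and $\gamma_b^{\pm1}$. Put $C_1=2(2L)^5$, take $m_0$ from Lemma~\ref{lem:factor}, and put $m=2m_0+2$.

Pass to a cyclic cover of genus $g\ge2m+2$ to which this handle lifts, and choose standard generators with $(a_g,b_g)=(a,b)$. Apply Lemma~\ref{lem:free} with $i=g-1$. Without changing $\gamma_a$ and $\gamma_b$, we arrange that for all $j\le2m$ the group $\rho\langle a_j,b_j\rangle$ is Zariski dense and no positive power of $\rho(a_j)$ is conjugate into $\Gamma$. The second condition excludes only countably many Jordan projections, and it rules out finite orbits in $X$. By the theorem of Benoist and Quint \cite{BQ}, every orbit in $X$ of a Zariski dense subgroup of $G$ is finite or dense. So all orbits of these $2m$ groups are dense.

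From now on $\Lambda$ and $\rho$ are fixed. We will construct a representation into $\Gamma$ which is $O(\delta)$-close to $\rho$, for every small $\delta$. The implied constants will not depend on $\delta$.

\smallskip\noindent\emph{Step 2: choice of the model.}
Let $e(j)\in\{0,1\}$ be the parity of $j$. For $t\in T$ we define $\rho_t$ on the handles $j=1,\dots,2m$ in turn. Put $p_j(t)=\prod_{i<j}[\rho_t(a_i),\rho_t(b_i)]$ and require
\begin{equation}\label{eq:family}
p_j(t)\rho_t(s)p_j(t)^{-1}=t^{e(j)}\,p_j(1)\rho(s)p_j(1)^{-1}\,t^{-e(j)}\qquad(s=a_j,b_j).
\end{equation}
Leave the remaining handles unchanged, except for handle $g-1$, which is given by Lemma~\ref{lem:free}. This is a smooth family with $\rho_1=\rho$. For small $\delta$ it lies in the neighborhood $\cW$ of Proposition~\ref{prop:cusp}.

Choose $x_1,\dots,x_m\in G$ so that $1,x_1,\dots,x_m$ have distinct images in $X$. We take $\delta$ so small that the balls of radius $4C_1\delta$ about these points embed disjointly in $X$. Now fix $\delta$, take models as in Proposition~\ref{prop:model} and Lemma~\ref{lem:factor}, and let $\eta\to0$. Write $h_j=[\hat a_j,\hat b_j]$.

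\smallskip\noindent\emph{Step 3: closing up the last handle.}
The maps $y\mapsto\gamma_a^{\mp1}y\hat a_g^{\pm1}$ and $y\mapsto\gamma_b^{\mp1}y\hat b_g^{\pm1}$ send $W(r)$ injectively into $W(2Lr)$ for $r\ge\delta$. Hence we can multiply $\hat a_g$ and $\hat b_g$ by elements of $\Sym(W(4L\delta))$ so that the new permutations satisfy
\begin{equation}\label{eq:block}
y\hat a_g'=\gamma_ay,\qquad y\hat b_g'=\gamma_by\qquad(y\in W(2\delta)).
\end{equation}
Their commutator is $h_g'=h_g\omega$. Here $\omega$ is a product of conjugates of elements of $\Sym(W(4L\delta))$ by words of length at most $4$ in $\hat a_g,\hat b_g$. Thus $\omega\in\Sym(W(C_1\delta))$.

Apply Lemma~\ref{lem:factor} and insert identity factors to write $\omega^{-1}=\zeta_1\cdots\zeta_{m-1}$, with $\zeta_i\in\cN(f_{e(i)})\cap\Sym(W(2C_1\delta))$. Put $\zeta_m=\Pi^{-1}\in\cN(f_0)$. Then
\begin{equation}\label{eq:relation}
\zeta_1\cdots\zeta_m\,h_1\cdots h_{g-1}h_g'=1.
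\end{equation}

\smallskip\noindent\emph{Step 4: gathering the branch points.}

\begin{claim}\label{claim:handle}
Let $j\le2m$, let $\zeta\in\cN(f_{e(j)})$ and let $U$ be a ball. Then
\[
\zeta\,h_1\cdots h_j=\zeta'\,h_1\cdots h_{j-1}[\hat a_j',\hat b_j'],
\]
where $\zeta'\in\cN(f_{e(j)},U)$ and $d(f(y\hat s'),f(y)\rho(s))=O(\delta)+o(1)$ for $s=a_j,b_j$.
\end{claim}
\begin{proof}
Let $P=h_1\cdots h_{j-1}$. The left-hand side is $\zeta[P\hat a_jP^{-1},P\hat b_jP^{-1}]P$. By Proposition~\ref{prop:model}(i) and \eqref{eq:family}, the permutation $P\hat sP^{-1}$ tracks $p_j(1)\rho(s)p_j(1)^{-1}$ in the gauge $f_{e(j)}$. Apply Lemma~\ref{lem:steer} and conjugate the new pair back by $P$. The estimate holds because $d(f_0,f_1)\le\delta$ and $d(f(yP),f(y)p_j(1))=O(\delta)+o(1)$.
\end{proof}

We use the claim once for each of the handles $2m,2m-1,\dots,1$, in this order. In this way, handles $1,\dots,j$ are still unchanged when handle $j$ is used.

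First, for $i=m,\dots,1$, use handle $m+i$ to replace the last factor $\zeta_i$ in \eqref{eq:relation} by $\zeta_i'\in\cN(f_{e(i)},x_iB(\delta))$. The support of $\zeta_i'$ lies over $x_iB(2\delta)$. So $\zeta_i'$ commutes with $\zeta_1,\dots,\zeta_{i-1}$ and with the other $\zeta_l'$, and we move it to the front.

Next, for $i=m,\dots,1$, use handle $i$ to replace the last factor $\zeta_i'$ by $\zeta_i''\in\cN(f_{e(i)},B(\delta))$. This permutation lies in $\Sym(W(2\delta))$, so we can move it to the left of $\zeta_1',\dots,\zeta_{i-1}'$.

Write $\hat a_j',\hat b_j'$ for the resulting permutations, whether or not they were changed. Equation \eqref{eq:relation} has become
\[
\zeta''\prod_{j=1}^g[\hat a_j',\hat b_j']=1,\qquad\zeta''\in\Sym(W(2\delta)).
\]

\smallskip\noindent\emph{Step 5: cancelling the branch points.}
Reading this equation on the finite set $\Gamma\backslash Y$, we see that $\zeta''$ is even. Hence $\zeta''=[\sigma,\sigma']$ with $\sigma,\sigma'\in\Sym(W(2\delta))$ \cite{Ore}. By \eqref{eq:block}, the permutations $\hat a_g'$ and $\hat b_g'$ commute with $\Sym(W(2\delta))$. Therefore
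\[
[\hat a_g'\sigma,\hat b_g'\sigma']=[\hat a_g',\hat b_g']\,\zeta''.
\]
With this last modification the surface relation holds exactly. We obtain a right action of $\Lambda$ on $Y$ which commutes with $\Gamma$. For small $\eta$ it satisfies $d(f(ys),f(y)\rho(s))=O(\delta)$ for all $y\in Y$ and $s\in\Sigma$.

Choose $y\in Y$. The subgroup $\Lambda'=\{\gamma\mid y\gamma\in\Gamma y\}$ has finite index, and the equation $y\gamma=\rho'(\gamma)y$ defines a homomorphism $\rho':\Lambda'\to\Gamma$. The map $\phi(\gamma)=f(y\gamma)$ shows that $\rho'$ is $O(\delta)$-close to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Take $\Lambda'$ from Lemma~\ref{lem:submersion}, and a compact set $\mathcal T$ of triples meeting every $\Lambda'$-orbit. By (H3), there is a closed ball $\cW$ about $\rho|\Lambda'$ on which the maps $\Psi_\tau$, $\tau\in\mathcal T$, form a $C^1$-compact family of submersions. By Lemma~\ref{lem:criterion}(i), the $r$-neighborhood of the algebraic set $\cZ$ has volume $O(r^4)$. Hence
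\begin{equation}\label{eq:tube}
\operatorname{Leb}\{\rho'\in\cW\mid d(\Psi_\tau(\rho'),\cZ)\le r\}\le Cr^4\qquad(\tau\in\mathcal T).
\end{equation}
Shrink $\cW$ so that Lemma~\ref{lem:cover} holds with $\theta=1/8$. Then $\mathcal T$ is covered by at most $Cr^{-3-3\theta}$ products $J_1\times J_2\times J_3$. Choose one $\tau\in\mathcal T$ in each. If $\xi_{\rho'}$ sends a triple of this product into $\cZ$, then $\Psi_\tau(\rho')$ is within $Cr^{1-\theta}$ of $\cZ$. By \eqref{eq:tube}, the set of $\rho'\in\cW$ whose limit map sends some triple into $\cZ$ has measure at most
\[
Cr^{4(1-\theta)-3(1+\theta)}=Cr^{1/8}.
\]
Let $r\to0$ and apply Lemma~\ref{lem:criterion}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Deform $\rho$ slightly so that it becomes Zariski dense. Theorem~\ref{thm:open} and Lemma~\ref{lem:trans} give a stably strongly dense representation $\rho_1$ which is $\epsilon/2$-close to the original one. Apply Theorem~\ref{thm:approx} to $\rho_1$ with a sufficiently small error, and use Lemma~\ref{lem:trans} again.
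\end{proof}

The statements about $\SL_n(\bZ)$ and $\operatorname{Sp}_{2n}(\bZ)$ follow, since their torsion-free subgroups of finite index embed as lattices in the adjoint groups.

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
Take a central division algebra of degree $n$ over $\bQ$ which splits over $\bR$. Let $\Gamma$ be a torsion-free subgroup of finite index in the norm one units of an order. It is a uniform lattice in $\PSL_n(\bR)$, and Theorem~\ref{thm:main} gives $\rho'$ with values in $\Gamma$. Let $h=\rho'(\gamma)\ne1$. Its eigenvalues are real and $h\pm1$ is invertible, so $\lambda_i(h)\ne0$ for all $i$.

If $n$ is prime, $h$ generates a field of degree $n$. So an element of the Galois group permutes the eigenvalues of $h$ as an $n$-cycle. The rational linear relations among the $\lambda_i(h)$ form a proper subspace of $\bQ^n$ which is invariant under this cycle and contains $(1,\dots,1)$. Since $n$ is prime, it is the line spanned by this vector. By Baker's theorem \cite{Baker}, logarithms of algebraic numbers which are linearly independent over $\bQ$ are linearly independent over $\overline{\bQ}$. This proves the last assertion.
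\end{proof}

\section{Further Discussions and Questions}\label{sec:discussion}
For a uniform lattice one can take $K=X$ in Proposition~\ref{prop:cusp}. The proof of Theorem~\ref{thm:approx} then applies to $\PSL_2(\bR)$ as well, and it recovers the theorem of \cite{KM} without pairs of pants. For $\PSL_2(\bZ)$ the failure occurs in Proposition~\ref{prop:cusp}, since horoballs give infinite components.

We have not answered Question~\ref{qu:main} for the six small types. For them the count in Lemma~\ref{lem:criterion} gives only $1$, $2$ or $3$, so general position no longer keeps the triples of the limit curve away from $\cZ$.

\begin{question}
Do $\SL_3(\bZ)$ and $\SL_4(\bZ)$ contain the image of a strongly dense Hitchin representation?
\end{question}

Our arguments give no bound on the degree of the covers. For Theorem~\ref{thm:open}, the cover is needed only in Lemma~\ref{lem:submersion}.

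\begin{question}
Assume that $G$ is not small. Do the strongly dense representations contain an open dense subset of the Hitchin component of every closed surface?
\end{question}

Finally, Corollary~\ref{cor:eigen} relies on division algebras and says nothing about $\SL_n(\bZ)$.

\begin{question}
Is there a Hitchin representation into $\SL_{2k+1}(\bZ)$ for which no non-trivial element has the eigenvalue $1$?
\end{question}

\appendix
\section{Stability of the Limit Map}\label{app:stability}
We prove Lemma~\ref{lem:stability} by the usual nested ball argument. Write $\xi=\xi_\rho$ and take $\epsilon_0$ from \eqref{eq:contract}, with $3D$ in place of $D$. We will use that $\phi(\gamma)^{-1}\phi(\gamma\gamma')\to\rho(\gamma')$ as $\epsilon\to0$, uniformly in $\gamma$ and $\phi$, for $\gamma'$ in any finite set.

Given a ray ending at $x$, choose $\gamma_io$ within $D$ of its point at time $iL$. By \eqref{eq:contract}, we can fix $L$ so that $\rho(\gamma_i^{-1}\gamma_{i+1})$ is $\frac14$-Lipschitz on the $\epsilon_0$-ball about $\xi(\gamma_{i+1}^{-1}x)$. We may assume that $\epsilon_1$ is small in terms of $L$ and $\epsilon_0$. For small $\epsilon$, the element $\phi(\gamma_i)^{-1}\phi(\gamma_{i+1})$ is $\frac12$-Lipschitz on that ball and sends its center within $\epsilon_1/2$ of $\xi(\gamma_i^{-1}x)$. So for each $r\in[\epsilon_1,\epsilon_0]$ the sets
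\[
V_i(r)=\phi(\gamma_i)\,\overline B\big(\xi(\gamma_i^{-1}x),r\big)
\]
are nested and shrink to a point $\xi'(x)$, which does not depend on $r$.

Let $(\gamma_j')$ come from another ray ending at $x$. For each large $i$ there is $j$ with $|\gamma_i^{-1}\gamma_j'|\le L+2D+1$, and then $V_j'(\epsilon_1)\subset V_i(\epsilon_0)$. So $\xi'(x)$ is independent of all choices, and $\xi'$ is $\rho'$-equivariant. Starting the ray at $\gamma o$ gives the estimate of the lemma for $\xi'$. This estimate shows that $\xi'(x')\in V_i(\epsilon_0)$ for $x'$ near $x$. Hence $\xi'$ is continuous.

It remains to see that $\xi'$ is positive. The quadrilaterals formed by adjacent triangles of the Farey tessellation lie in a compact set modulo $\Lambda$. By the estimate and the openness of positivity, $\xi'$ is positive on each of them when $\epsilon_1$ is small. It is therefore positive on the set of all Farey vertices. Given a cyclically ordered tuple, enclose each of its points in two strictly nested arcs with Farey endpoints, the outer arcs being disjoint. By continuity, the image of each point lies in the closure of the diamond of the inner arc, and hence in the open diamond of the outer arc; see \cite[Sections~2 and~3]{GLW}. So the image of the tuple is positive. By (H1), $\rho'$ is Hitchin with limit map $\xi'$.\qed

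\end{document}
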